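\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,esint}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\Z}{\mathcal Z}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
\newcommand{\dd}{\mathfrak d}
\newcommand{\sm}{\mathfrak s}
\newcommand{\nm}[1]{\left\|#1\right\|}
\newcommand{\mor}[1]{\llbracket #1\rrbracket}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Non-resistive MHD in bounded domains]{Global well-posedness of the viscous non-resistive incompressible MHD system in an arbitrary smooth bounded domain}
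\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q35, 76D03, 76W05, 35B25}
\keywords{MHD; Global well-posedness; Bounded domain; Glancing field lines.}

\begin{document}

\begin{abstract}
We study viscous, perfectly conducting, incompressible fluids in a smooth bounded domain of $\R^3$ with the no-slip condition. We prove that small perturbations of a uniform magnetic field, in the class of fields that can relax to it, exist globally and decay at an algebraic rate. Nothing is assumed about the shape of the domain or about the way the field lines touch the wall. This solves the incompressible case of the problem that Tan and Wang posed as the final goal of their work on the flat layer. The main ingredient is a Morrey estimate on thin flux tubes for a degenerate Stokes system, with an exponent strictly above the critical one.
\end{abstract}

\maketitle

\section{Introduction}

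\subsection{Formulation}
Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary. An incompressible viscous fluid without electrical resistance in $\Omega$ obeys
\begin{equation}\label{euler}
\begin{cases}
\p_t\tilde\rho+\tilde u\cdot\nabla\tilde\rho=0&\text{in }\Omega\\
\tilde\rho(\p_t\tilde u+\tilde u\cdot\nabla\tilde u)-\mu\Delta\tilde u+\nabla\tilde p=\kappa\tilde B\cdot\nabla\tilde B&\text{in }\Omega\\
\p_t\tilde B+\tilde u\cdot\nabla\tilde B=\tilde B\cdot\nabla\tilde u&\text{in }\Omega\\
\dv\tilde u=\dv\tilde B=0&\text{in }\Omega\\
\tilde u=0&\text{on }\p\Omega.
\end{cases}
\end{equation}
The unknowns are the density $\tilde\rho$, the velocity $\tilde u$, the total pressure $\tilde p$ and the magnetic field $\tilde B$, and $\mu,\kappa>0$ are constants. Our subject is the stability of the rest state with a uniform field $\bar B\ne0$.

In the whole space, global small solutions near $\bar B$ were found in \cite{BSS} for ideal fluids. For \eqref{euler} with constant density they were found in \cite{LXZ,RWXZ} in two dimensions and in \cite{XZ,AZ} in three. For periodic boxes see \cite{PZZ} and the recent paper \cite{CS}. Tan and Wang \cite{TW} treated a flat layer crossed transversally by $\bar B$, for both compressible and incompressible fluids. A planar strip with a tangential field was treated in \cite{RXZ}. Later works include magnetic inhibition \cite{JJ}, the half-plane \cite{JKRWZ} and micropolar fluids in a layer \cite{Z}. The walls in these stability theorems are flat. The paper \cite{FSZ} on bounded domains concerns a different regime, in which the whole field is small.

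In \cite[Section 2]{TW} the authors name a domain with curved boundary, such as a smooth bounded domain, as the final goal of their project. Such a domain always has points where $\bar B$ is tangent to the wall. At these points the magnetic tension gives no control of normal derivatives. If the wall is concave there, neighbouring field lines have very different lengths, and one expects thin internal layers like those of \cite{HL}. We know of no earlier published global stability theorem for \eqref{euler} near $\bar B$ in a smooth bounded domain. Here we prove one for every such domain.

\subsection{Conserved quantities}
Let $X(t,x)=x+\eta(t,x)$ solve $\p_tX=\tilde u(t,X)$, starting from a diffeomorphism $X_0$ of $\overline\Omega$. Put
\[
\F=I+\nabla\eta,\qquad \A=\F^{-T},\qquad (\rho,u,p,B)=(\tilde\rho,\tilde u,\tilde p,\tilde B)\circ X.
\]
The quantities $\rho$, $\det\F$, $\A^TB$ and $\eta|_{\p\Omega}$ do not depend on time. As observed in \cite{TW}, convergence of $(\eta,B)$ to $(0,\bar B)$ therefore forces
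\begin{equation}\label{cons}
\det\F=1,\quad B=\bar B+\bar B\cdot\nabla\eta\quad\text{in }\Omega,\qquad \eta=0\quad\text{on }\p\Omega.
\end{equation}
We impose \eqref{cons} at $t=0$, and it then holds for all time. The density $\rho=\rho_0(x)$ is a given function.

\subsection{Reformulation}
By \eqref{cons} the Lorentz force is $\kappa(\bar B\cdot\nabla)^2\eta$. After a rotation and a change of the time unit, which multiplies $\rho_0$ by a constant, the problem becomes
\begin{equation}\label{lag}
\begin{cases}
\p_t\eta=u&\text{in }\Omega\\
\rho_0\p_tu-\Delta_\A u+\nabla_\A p=\p_3^2\eta&\text{in }\Omega\\
\dv_\A u=0,\quad\det\F=1&\text{in }\Omega\\
\eta=u=0&\text{on }\p\Omega\\
(\eta,u)|_{t=0}=(\eta_0,u_0).
\end{cases}
\end{equation}
Here $\nabla_\A=\A\nabla$, $\dv_\A w=\dv(\A^Tw)$ and $\Delta_\A w=\dv(\G\nabla w)$ with $\G=\A^T\A$.

\section{Main results}

We call $(\eta_0,u_0)\in C^\infty(\overline\Omega)$ \emph{compatible} if it satisfies the third and fourth lines of \eqref{lag}, and all time derivatives of $u$ at $t=0$, computed from the equations, vanish on $\p\Omega$.

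\begin{thm}\label{main}
Let $\Omega\subset\R^3$ be any smooth bounded domain. There is $\delta=\delta(\Omega)\in(0,1/10]$ with the following property. Let $\rho_0\in C^\infty(\overline\Omega)$ be positive and let $0<\alpha\le\delta/20$. Then there are an integer $m_0$ and $\varepsilon_0>0$ such that compatible data with
\[
\varepsilon:=\nm{\eta_0}_{H^{m_0}}+\nm{u_0}_{H^{m_0}}\le\varepsilon_0
\]
generate a unique solution of \eqref{lag} which is smooth on $[0,\infty)\times\overline\Omega$. It satisfies
\begin{align}
\nm{\nabla\eta}_{L^\infty}+(1+t)^{1/2}\nm{\p_3\eta}_{L^\infty}+(1+t)\nm{\nabla u}_{L^\infty}&\ls\varepsilon(1+t)^{-\delta/3},\label{dec1}\\
\nm{\p_3\eta}_{L^2}+(1+t)\nm{u}_{L^2}&\ls\varepsilon(1+t)^{-1+2\alpha}.\label{dec2}
\end{align}
\end{thm}

\begin{remark}
The map $X(t)$ is a diffeomorphism of $\overline\Omega$, so we obtain a global smooth solution of \eqref{euler}. It has $\nabla\tilde u\in L^1(0,\infty;L^\infty)$ and $\|\tilde B-\bar B\|_{L^\infty}\ls\varepsilon(1+t)^{-1/2-\delta/3}$. As in \cite{TW}, the density need not be close to a constant. Compatible data arise, for instance, by stirring the rest state with a small smooth force that is compactly supported in time.
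\end{remark}

\begin{remark}
The domain may have holes and cavities. Its boundary may contain segments parallel to $\bar B$, and a field line may touch it infinitely often and to infinite order. The exponent $\delta$ can be taken independent of the direction of $\bar B$.
\end{remark}

\begin{remark}
In contrast with the layer, our estimates allow high Sobolev norms to grow polynomially. We do not claim that the rates are optimal, and we do not treat the compressible system of \cite{TW}.
\end{remark}

As in \cite{TW}, we take the local theory as standard. The term $\p_3^2\eta=\p_3^2\eta_0+\int_0^t\p_3^2u$ is a Volterra perturbation of the Stokes system, so the schemes of \cite{So,LS,GT1} apply. We use the following two facts. Compatible data generate a unique smooth solution, which can be continued as long as $\nm\eta_{H^5}+\nm u_{H^5}$ is bounded. Given $T_1$ and $k$, there is $m_0$ such that, for small $\varepsilon$, this solution exists on $[0,2T_1]$ and has space-time $C^{k+1}$ norm at most $C(T_1,k)\varepsilon$. Theorem \ref{main} is thus reduced to the a priori estimate of Theorem \ref{ap}.

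We now describe the proof. At time $t$ put $h=t^{-1/2}$. The slow motion is governed by the Stokes operator associated with $-\lambda\Delta-\p_3^2$, where $|\lambda|\approx h^2$. The energy method suggests that $D\eta=(h\nabla\eta,\p_3\eta)$ has size $h^2$ in $L^2$. Near a tangency, however, the solution can vary across a box with sides $h,h,h^2$. To keep $\nabla\eta$ bounded, one must gain a factor $h^{1+}$ over the trivial passage from $L^2$ to $L^\infty$. We obtain it in two halves.

First, the $L^2$ norm of $D\eta$ on a vertical tube of radius $r\ge h$ decays like $r^{1/2+\delta}$. Magnifying a tube leads to a chain of planar Dirichlet problems in half-planes, one for each tangency, and a Wirtinger inequality for the whole chain yields an exponent above $1/2$. Second, inside a tube of radius $h$ the wall looks, at all but boundedly many scales, like a plane or a flat crack. This gives $L^q$ estimates for every $q<4$. In both steps the pressure is removed by a localized form of Ukai's formula \cite{U}. Both steps use compactness in the spirit of \cite{AL}. They are carried out in Section \ref{secres}.

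Section \ref{secnl} treats the nonlinear problem in two tiers, an idea from \cite{GT2,TW}. The high tier is a Sobolev norm adapted to the local length scales, and it may grow like $t$. The low tier is the Morrey norm just described, and it decays almost like $t^{-1}$.

\smallskip
\noindent{\bf Notation.} We write $x=(x_*,x_3)$, and $\nm\cdot$ and $\ip{\cdot,\cdot}$ for the norm and inner product of $L^2$. Functions on $\Omega$ are extended by zero, and $\mathcal H=\{v\in H_0^1(\Omega):\dv v=0\}$. We fix a smooth function $d$ on $\R^3$ which is positive in $\Omega$, negative outside $\overline\Omega$, constant near infinity, and equal to the signed distance near $\p\Omega$. We fix $R$ with $\overline\Omega\subset\{|x|<R\}$.

For $0<h\le1$ let $D=D_h=(h\nabla,\p_3)$. The \emph{stretched coordinates} are $(y,z)=(x_*/h,x_3)$, and $\dd(x)\ls1$ is the distance from $x$ to $\p\Omega$ in these coordinates. For $a\in\R^2$ put
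\[
\C_r(a)=\{|x_*-a|<r\},\qquad \omega=\omega_{a,r}=(1+|x_*-a|^2/r^2)^{-3/8}.
\]
Let $\beta=\frac12+\delta$ and $q=4-\sigma$, where $0<\sigma<1$. For $p=2,q$ define
\begin{equation}\label{norms}
[f]_{p,h}=h^{(1-\beta)(1-2/p)}\sup_{a,\ r\ge h}\Big(r^{-2\beta}\int\omega_{a,r}^2|f|^p\Big)^{1/p},\qquad \mor f_h=[f]_{2,h}+[f]_{q,h}.
\end{equation}
Since $\beta<3/4$, replacing $\omega_{a,r}$ by the indicator of $\C_r(a)$ gives equivalent norms. In particular,
\begin{equation}\label{tube}
\nm f_{L^p(\C_h)}\ls h^{\beta-1+2/p}[f]_{p,h}.
\end{equation}
Implicit constants never depend on $h$, $a$, $r$, time or the data. The operators $Q,\mathcal B,U_j,V_j,I_1$ and the term \emph{singular operator} are defined in Appendix \ref{app}.

\section{The resolvent problem}\label{secres}

Let $\lambda=h^2\varsigma$ with $|\varsigma|=1$ and $\operatorname{Re}\varsigma\ge0$. Put
\[
\mathfrak a(v,\varphi)=\lambda\ip{\nabla v,\nabla\varphi}+\ip{\p_3v,\p_3\varphi}.
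\]
Then $\operatorname{Re}(\varsigma^{-1/2}\mathfrak a(v,v))\ge2^{-1/2}\nm{Dv}^2$. So for $G\in L^2(\Omega)$ there is a unique $v\in\mathcal H$ with
\begin{equation}\label{res}
\mathfrak a(v,\varphi)=\ip{G,D\varphi}\quad\text{for all }\varphi\in\mathcal H,
\end{equation}
and $\nm{Dv}\ls\nm G$. In this section we estimate $v$ in the norms \eqref{norms}.

\subsection{Estimates on tubes}

\subsubsection{The limit problem}
We begin with the problem seen at small scales around a vertical line.

\begin{lem}\label{model}
Let $E_+\subset E\subset\R$ be closed sets with $E_+\supset\{|z|\ge R\}$. Let $n:\R\to S^1$ be $L$-Lipschitz, and put
\[
\mathcal O=(\R^2\times E_+)\cup\{(y,z):z\in E,\ y\cdot n(z)\le0\}.
\]
Let $v\in H^1(\R_z;L^2_{\rm loc}(\R^2_y))$ satisfy $\dv_yv_*=0$, and let $v(\cdot,z)$ vanish on the section of $\mathcal O$ for every $z$. Suppose that
\begin{equation}\label{limit}
\int\p_zv_*\cdot\p_z\nabla_y^\perp f=0=\int\p_zv_3\,\p_z\dv_y(yf)\quad\text{for all }f\in C_c^\infty(\R^3\setminus\mathcal O).
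\end{equation}
Then there is $\gamma=\gamma(R,L)\in(\frac12,\frac35]$ such that
\[
\int_{|y|<r}|v|^2\le C(R)\,r^{2\gamma}\int_{|y|<1}|\p_zv|^2,\qquad 0<r\le1.
\]
\end{lem}

\begin{proof}
{\bf Test functions.} Let $j\in\{0,1\}$, and let $f\in H^1(\R;H^j(\R^2))$ have compact support and vanish on $\mathcal O$. We claim that $f$ is a limit, in this space, of functions in $C_c^\infty(\R^3\setminus\mathcal O)$.

A Hilbert-valued $H^1$ function vanishing on a closed set is the limit of $(1-\epsilon/\nm{f(z)})_+f(z)$, which vanishes near that set. So we may assume $f=0$ for $z$ near $E_+$. After a partition of unity in $z$ and a small translation in $y$, we may also assume $f=0$ when $z\in E$ and $y\cdot n(z)<2\epsilon$. Now split $f$ by a cutoff in $y\cdot n(z)$ that changes between $\epsilon$ and $2\epsilon$. One part vanishes near $\mathcal O$. The other vanishes for all $z\in E$, so the first observation applies to it. Mollification proves the claim.

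{\bf The vertical component.} The set $\mathcal O$ is invariant under $y\mapsto sy$ for $s>0$. By \eqref{limit}, the integral $\int\p_zv_3(sy,z)\p_zf$ is therefore independent of $s$. Take for $f$ the conjugate of $v_3(sy,z)-v_3(y,z)$, multiplied by a nonnegative cutoff in $y$. We find that $v_3$ is homogeneous of degree zero in $y$. This gives the estimate for $v_3$.

{\bf A Wirtinger inequality.} Let $\Psi\in H^1(\R;H^1(S^1))$. Suppose that, for $z\in E$, $\Psi(z)$ vanishes on the half circle centred at $-n(z)$, and that $\Psi=0$ for $|z|\ge R$. Put $\chi=\p_z\Psi$ and $\mathcal I=\iint|\p_\phi\chi|^2$. We claim that there is $c\in H^1(\R)$, vanishing on $E$, with
\begin{equation}\label{wirt}
\iint|\chi-c'(z)|^2\,d\phi\,dz\le\gamma^{-2}\mathcal I.
\end{equation}
For almost every $z\in E$ the function $\chi(z)$ vanishes on a half circle, so Wirtinger's inequality holds there with constant $1$.

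Let $J=(z_1,z_2)$ be a component of $\R\setminus E$, and put $\chi_J=(\Psi(z_2)-\Psi(z_1))/|J|$. On $J$ let $c'$ be the angular mean of $\chi-\chi_J$. Then $\int_Jc'=0$, and $\chi-\chi_J-c'$ also satisfies Wirtinger's inequality with constant $1$. By orthogonality in $z$, it remains to estimate $\chi_J$.

The two half circles at $z_1$ and $z_2$ overlap in an arc of some length $\vartheta_J\in[0,\pi]$, and $\chi_J$ vanishes there. Hence
\begin{equation}\label{w1}
\nm{\chi_J}^2\le(2-\vartheta_J/\pi)^2\nm{\p_\phi\chi_J}^2.
\end{equation}
If $\vartheta_J<\pi/2$, then $|J|\ge\pi/(2L)$, so there are at most $4RL/\pi$ such components. For each of them, the point opposite the midpoint of the overlap lies within $\vartheta_J/2$ of both half circles. Since $\sup_z\nm{\p_\phi\Psi}^2\ls\mathcal I$, we have $|\chi_J|^2\ls\vartheta_J\mathcal I$ at that point. Wirtinger's inequality on the two arcs between these antipodal points gives
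\begin{equation}\label{w2}
\nm{\chi_J}^2\le2\nm{\p_\phi\chi_J}^2+C\vartheta_J\mathcal I.
\end{equation}
Fix a small $\vartheta_*=\vartheta_*(R,L)$. By the pigeonhole principle there is $\vartheta=\vartheta_*^{2^i}$, with $i\le4RL/\pi+1$, such that no $\vartheta_J$ lies in $(\vartheta^2,\vartheta)$. Use \eqref{w1} when $\vartheta_J\ge\vartheta$ and \eqref{w2} otherwise. The resulting constant in \eqref{wirt} is at most $(2-\vartheta/\pi)^2+C\vartheta^2\le4-\vartheta$. This proves the claim.

{\bf The horizontal components.} Write $v_*=\nabla_y^\perp\psi$, where $\psi(\cdot,z)$ has mean zero on $\{|y|<1,\ y\cdot n(z)<0\}$. Then $\psi\in H^1(\R;H^1_{\rm loc})$, and $\psi$ vanishes on $\mathcal O$. Put $\chi=\p_z\psi$ and $e(r)=\int_{|y|<r}|\nabla_y\chi|^2$.

We use a Saint-Venant argument, cf.\ \cite{OY}. Test \eqref{limit} with radial cutoffs times the conjugate of $\psi-c(z)$, where $c\in H^1(\R)$ vanishes on $E$. By separability, for almost every $r$ and all such $c$,
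\[
e(r)=r\iint_{|y|=r}\p_r\chi\,\overline{(\chi-c')}\,d\phi\,dz.
\]
By \eqref{wirt}, $e(r)\le re'(r)/(2\gamma)$. Thus $e(r)\le r^{2\gamma}e(1)$, and Poincar\'e's inequality in $z$ finishes the proof.
\end{proof}

\subsubsection{A weighted energy inequality}
Fix $|a|\le R$, and write
\[
\omega_r=\omega_{a,r},\qquad N(r)=\nm{\omega_rDv},\qquad g(r)=\nm{\omega_rG}.
\]
Let $S_\ell$ be a standard mollifier in $x_*$ at scale $\ell$.

\begin{lem}\label{garding}
There is $c>0$ such that, for $h/c\le r\le1$,
\[
N(r)\ls g(r)+\nm{\omega_rS_{cr}v}+r^{3/4}\nm{Dv}.
\]
\end{lem}

\begin{proof}
Write $\omega=\omega_r$. Take the operators and cutoffs of Lemma \ref{ukai} with a small error $\iota$, and define
\[
\mathcal T=Q\sum_j\chi_j\big(V_j\omega^2U_j+\omega^2(I-V_jU_j)\big)\chi_j.
\]
Then $\mathcal Tv\in\mathcal H$. On solenoidal fields supported in $\overline\Omega$ we have $\mathcal T=\omega^2+\mathcal K$, where
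\[
\mathcal K=[Q,\omega^2]+Q\sum_j\chi_j[V_j,\omega^2]U_j\chi_j.
\]

Let $F$ be one of the fields $\p_3v$, $h\p_iv$. It is solenoidal in $\R^3$, so $|(I-\mathbb P)\chi_jF|\ls_\iota I_1|F|$. In $\ip{F,\mathcal TF}$ replace $U_j,V_j$ by $U_j^0,V_j^0$, and $\chi_jF$ by $\mathbb P\chi_jF$. The term containing $I-V_j^0U_j^0$ then vanishes. Since $\dv V_j^0=0$, the contribution of $Q-I=-\mathcal B\dv$ involves only $\mathcal B^*F$, and $|\mathcal B^*F|\ls I_1|F|$. Using \eqref{ukid} and the bounded overlap of the cutoffs, we get
\[
\ip{F,\mathcal TF}=\sum_j\nm{\omega U_j^0\mathbb P\chi_jF}^2+O(\iota)\nm{\omega F}^2+O_\iota\big(\nm{\omega F}\nm{\omega I_1|F|}\big).
\]
Because $V_j^0U_j^0\mathbb P=\mathbb P$, the sum is at least $c_0\nm{\omega F}^2-C_\iota\nm{\omega I_1|F|}^2$, with $c_0$ independent of $\iota$. Now fix $\iota\ll c_0$. Splitting the kernel of $I_1$ at distance $\epsilon$ gives
\[
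\nm{\omega I_1|F|}\le C\epsilon\nm{\omega F}+C_\epsilon r^{3/4}\nm F.
\]

It remains to estimate $D\mathcal Tv-\mathcal TDv$ in $L^2(\omega^{-2})$. Recall that $\nm{\omega v}\ls N(r)$, by Poincar\'e's inequality in $x_3$. The commutator with $h\nabla$ is $O(h/r)N(r)$. Since $\p_3\omega=0$, the commutator with $\p_3$ is a finite sum of terms $P_1[P_2,\omega^2]P_3v$. Here $P_1$ is a singular operator, $P_2$ has a standard Calder\'on--Zygmund kernel, and $P_3$ is $I$, $U_j\chi_j$ or $U_j(\p_3\chi_j)$.

Write $v=S_\ell v+(I-S_\ell)v$. The first part contributes $O(\nm{\omega S_\ell v})$. For the second, commute $S_\ell$ with $P_3$ at a cost $O(\ell)N(r)$, and split the kernel of $P_2$ smoothly at distance $\epsilon r$.
\begin{itemize}
\item The near part of $[P_2,\omega^2]$ is bounded by $C\epsilon\omega^2$ times the maximal function.
\item For the far part write $(I-S_\ell)f=\ell\dv_*f'$, where $\nm{\omega f'}\ls\nm{\omega f}$, and integrate by parts. This gains a factor $\ell/(\epsilon r)$.
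\end{itemize}
Thus the second part contributes $O(\epsilon+\ell/(\epsilon r))N(r)$.

Finally take $\varphi=\mathcal Tv$ in \eqref{res}, multiply by $\varsigma^{-1/2}$ and take real parts. The right side is $O(g(r)N(r))$. Choosing first $\epsilon$ and then $c=\ell/r$ small proves the lemma.
\end{proof}

\subsubsection{Iteration}
Let $L$ be $\pi/2$ times a bound for $|\nabla^2d|$, and let $\gamma$ be given by Lemma \ref{model}. From now on we fix $\delta>0$ with $\beta=\frac12+\delta<\gamma$.

\begin{prop}\label{morrey}
The solution of \eqref{res} satisfies $[Dv]_{2,h}\ls[G]_{2,h}$.
\end{prop}

\begin{proof}
It suffices to consider $|a|\le R$ and $r\le1$. Put
\[
E_+(r)=\{|z|\le R:d(a,z)\le-r\},\qquad E(r)=\{|z|\le R:d(a,z)\le r\}.
\]
Call $r$ \emph{$\epsilon$-good} if $h/\epsilon\le r\le\epsilon$ and, for each of these two families, the sets at $\epsilon r$ and $r/\epsilon$ are nonempty and within Hausdorff distance $\epsilon$. Both families are monotone in $r$. Cover $[-R,R]$ by intervals of length $\epsilon/2$. Each interval changes between meeting and missing the set at most once. Hence at most $C(\epsilon,\theta)$ of the scales $\theta^j\ge h$ fail to be $\epsilon$-good.

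We claim that there is $C_0$ with the following property. For each $\theta\in(0,1/4)$ there is $\epsilon>0$ such that
\begin{equation}\label{step}
N(\theta r)\le C_0\theta^\gamma N(r)+\epsilon^{-1}g(r)\quad\text{for every $\epsilon$-good }r.
\end{equation}
Given the claim, fix $\theta$ with $C_0\theta^\gamma\le\theta^\beta/2$. Use \eqref{step} at good scales and $N(\theta r)\le N(r)$ at the others. Together with $N(1)\ls\nm G$, this gives $N(r)\ls r^\beta[G]_{2,h}$.

Suppose that \eqref{step} fails along a sequence with $\epsilon_i\to0$. Normalize $N(r_i)=1$, so that $g(r_i)\to0$. Put $\hat v_i(y,z)=r_iv_i(a_i+r_iy,z)$. Along a subsequence:
\begin{itemize}
\item $a_i\to a$;
\item $\hat v_i\rightharpoonup\hat v$ in $H^1(\R;L^2_{\rm loc})$, with $\int_{|y|<1}|\p_z\hat v|^2\ls1$;
\item $E_+(s_i)\to E_+$ and $E(s_i)\to E$, with the same limits for $s_i=\epsilon_ir_i$ and $s_i=r_i/\epsilon_i$.
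\end{itemize}
Add $\{|z|\ge R\}$ to both limit sets. If $z\in E\setminus E_+$, then $d(a,z)=0$ and $d(a,\cdot)\ge0$ near $z$. So $\p_3d(a,z)=0$, and $n(z)=\nabla_*d(a,z)$ is a unit vector. Extend $n$ to an $L$-Lipschitz map $\R\to S^1$.

Taylor's formula gives
\[
d(a_i+r_iy,z)=d(a_i,z)+r_i\nabla_*d(a_i,z)\cdot y+O(r_i^2|y|^2).
\]
It follows that each compact subset of $\R^3\setminus\mathcal O$ eventually lies in the rescaled domain. It also follows that $\hat v(\cdot,z)$ vanishes on the section of $\mathcal O$: use the uniform H\"older continuity in $z$, and points $z_i\to z$ in $E_+(r_i/\epsilon_i)$ or in $E(\epsilon_ir_i)$.

The constraint reads $\dv_y\hat v_{i,*}+r_i\p_z\hat v_{i,3}=0$, so $\dv_y\hat v_*=0$. The fields $(\nabla_y^\perp f,0)$ and $(-r_iy\,\p_zf,\dv_y(yf))$ are solenoidal in the original variables. Insert them in \eqref{res} and use $h_i/r_i\to0$. We obtain \eqref{limit}.

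Now apply Lemma \ref{garding} at scale $\theta r_i$. We have $g(\theta r_i)\to0$ and $(\theta r_i)^{3/4}\nm{Dv_i}\ls\theta^{3/4}$. The region $|y|\ge1/2$ contributes $O(\theta^{3/4})$ to the mollified term. On $|y|\le1/2$ the functions $S_{c\theta}\hat v_i$ converge strongly. By Lemma \ref{model} and summation over dyadic annuli, their limit contributes $O(\theta^\gamma)$. Hence $\limsup N(\theta r_i)\le C\theta^\gamma$, with $C$ independent of $\theta$. This is a contradiction if $C_0>C$.
\end{proof}

\subsection{Higher integrability}

\subsubsection{The scalar equation}
Let $f^\flat(x)$ denote the $L^2$ average of $f$ over the stretched unit ball centred at $x$, and let $\nm\cdot_q$ be the norm of $L^q(\omega_{a,r}^2)$, where $r\ge h$.

\begin{lem}\label{scalar}
Let $h\le h_0(\sigma,\Omega)$. Suppose that $w\in H_0^1(\Omega)$ satisfies $\mathfrak a(w,\psi)=\ip{G,D\psi}$ for all $\psi\in H_0^1(\Omega)$. Then
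\begin{equation}\label{sc}
\nm{Dw}_q\ls\nm G_q+h^{-\sigma}\nm{(Dw)^\flat}_q.
\end{equation}
Moreover,
\begin{equation}\label{mink}
|\{\dd<s\}\cap\C_h(a)|\ls h^{2-\sigma}s.
\end{equation}
\end{lem}

\begin{proof}
We work in stretched coordinates, where the operator is $\varsigma\Delta_y+(1+\lambda)\p_z^2$. Let $B$ be a ball of radius $R_0\ls h^\sigma$. We shall prove that a solution of the homogeneous equation in $2B\cap\Omega$, vanishing on $\p\Omega$, satisfies
\begin{equation}\label{rh}
\Big(\fint_B|\nabla w|^{q_1}\Big)^{1/q_1}\ls\Big(\fint_{2B}|\nabla w|^2\Big)^{1/2}\quad\text{for each }q_1<4.
\end{equation}
Lemma \ref{shen} then applies on balls of radius $h^\sigma$, with $F_B$ the gradient of the solution of the Dirichlet problem in $4B\cap\Omega$ with source $G$. Summing over such balls gives \eqref{sc}, because $\omega$ is comparable on unit balls. In proving \eqref{rh} we may assume that $2B$ meets $\p\Omega$.

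{\bf The shape of the wall.} The domain is $\{f>0\}$, where $f=d/h$. Expand $\p_3d$ along the vertical line through the centre of $B$, to an order at least $1/\sigma$. On $4B$ this gives
\begin{equation}\label{poly}
\nabla_{y,z}f=(n_0,P(z))+O(R_0),
\end{equation}
where $n_0\in\R^2$ is constant and $P$ is a real polynomial of bounded degree.

If $|n_0|<1/2$, then $|\p_zf|\gtrsim1/h$. The wall is then nearly horizontal at all scales, and we put $\mathcal R=\Sigma=\emptyset$. We do the same if $P$ is constant. Otherwise let $\mathcal R$ be the set of complex roots of $P-i$, and let
\[
\Sigma=\{(y,z)\in4B:P(z)=0,\ f(y,z)=0\}.
\]
The set $\Sigma$ lies in boundedly many Lipschitz curves. Split the $z$-interval according to whether $|P|\le1$, $P\ge1$ or $P\le-1$. This shows that $\p\Omega\cap4B$ lies in boundedly many uniformly Lipschitz graphs. Hence
\begin{equation}\label{mk}
|\{\dd<s\}\cap B|\ls sR_0^2,
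\end{equation}
and \eqref{mink} follows by covering the tube with balls of radius $h^\sigma$.

{\bf One step.} Fix $x^0=(y^0,z^0)\in\p\Omega$, and put $e(s)=(\fint_{B_s(x^0)}|\nabla w|^2)^{1/2}$ for balls inside $2B$. Call $s$ \emph{$\epsilon$-regular} if no number $|z^0-\zeta|$ with $\zeta\in\mathcal R$ lies in $[\epsilon s,s/\epsilon]$. We claim that for each $\theta$ there is $\epsilon$ such that, if $h\le\epsilon$ and $s$ is $\epsilon$-regular, then
\begin{equation}\label{one}
e(\theta s)\le C\theta^{-1/2}e(s),\qquad\text{and}\qquad e(\theta s)\le Ce(s)\ \text{ if }\dist(x^0,\Sigma)\ge2s.
\end{equation}
Here $C$ is independent of $\theta$.

We argue by contradiction along a sequence with $\epsilon\to0$. Rescale $B_s(x^0)$ to the unit ball and normalize $e(s)=1$. By Lemma \ref{hardy}, the solutions converge strongly in $L^2$ along a subsequence. By Caccioppoli's inequality, it suffices to show that the limit is $O(|x|^{1/2})$ near the origin, and $O(|x|)$ in the second case of \eqref{one}. Off the limit of the complements, the limit solves $\varsigma\Delta_yw+\p_z^2w=0$.

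Suppose first that no root lies within $\epsilon s$ of $z^0$. Since
\[
(\arctan P)'=\operatorname{Im}\sum_{\zeta\in\mathcal R}(z-\zeta)^{-1},
\]
the direction of \eqref{poly} is asymptotically constant. The limit domain is a half-space, and the limit solution is Lipschitz.

Suppose next that $j\ge1$ roots lie within $\epsilon s$ of $z^0$. Since $P$ is real and $|P(z^0)-i|\ge1$, factorization gives
\[
P(z^0+sz)=\Lambda(\pm z^j+o(1)),\qquad \Lambda\to\infty.
\]
The rescaled domain is $\{n_0\cdot y+\int_0^zP(z^0+sz')\,dz'+o(1)>0\}$. If $j$ is even, its limit is a half-space. If $j$ is odd and the sign is negative, the limit is empty.

In the remaining case the integral attains its minimum $-b\le0$ at a zero of $P$, and this zero tends to $z=0$. The complement converges to the crack $\{z=0,\ n_0\cdot y\le b_\infty\}$, where $b_\infty=\lim b\in[0,\infty]$. The edge of the crack is a limit of points of the rescaled $\Sigma$. So, in the second case of \eqref{one}, the crack cuts the unit ball into two half balls, and the limit solution is Lipschitz.

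For a general crack the limit solution is $C^{1/2}$, uniformly in $b_\infty$. Indeed, its odd part in $z$ vanishes on the whole plane and is smooth on each side. Multiply the even part by a radial cutoff, and call the trace of the product $w_0$. In $z>0$ the product equals $\exp(-\varsigma^{1/2}z|D_y|)w_0$ plus a function that is smooth where the cutoff equals one. The Neumann condition off the crack says that $|D_y|w_0$ coincides there with a smooth function. Thus the ordinary harmonic extension of $w_0$ solves the mixed Dirichlet--Neumann problem with a straight interface and smooth data. By the classical estimate for that problem, $w_0$ is locally $C^{1/2}$. The complex Poisson kernel is dominated by the real one, so the even part is locally $C^{1/2}$ as well. This proves \eqref{one}.

{\bf Conclusion.} Given $\epsilon_0>0$, fix $\theta$ with $C\le\theta^{-\epsilon_0}$. Only boundedly many of the scales $\theta^jR_0$ are not regular. For $x\in B$, iterate \eqref{one} at the nearest boundary point down to scale $\dd(x)$, and then use the interior estimate. We obtain
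\[
|\nabla w(x)|\ls\Big(\frac{R_0}{\dd(x)}\Big)^{\epsilon_0}\Big(1+\frac{R_0}{\dist(x,\Sigma)}\Big)^{1/2}\Big(\fint_{2B}|\nabla w|^2\Big)^{1/2}.
\]
The set $\Sigma$ has codimension two. So \eqref{mk} and H\"older's inequality give \eqref{rh} when $\epsilon_0$ is small.
\end{proof}

\subsubsection{The Stokes system}

\begin{prop}\label{resolvent}
For $h\le h_0(\sigma,\Omega)$, the solution of \eqref{res} satisfies $\mor{Dv}_h\ls h^{-\sigma}\mor G_h$.
\end{prop}

\begin{proof}
By approximation we may take $G$ smooth, so that $v\in H^2$ and $Dv\in L^q$. Fix $a$ and $r\ge h$. We must prove
\[
\nm{Dv}_q\ls\mathcal L:=h^{-\sigma-(1-\beta)(1-2/q)}r^{2\beta/q}\mor G_h.
\]
Take the operators of Lemma \ref{ukai} with error $\iota$. Call a function \emph{harmless} if its $\nm\cdot_q$ norm is at most $C_\iota\mathcal L$. By Proposition \ref{morrey} and Lemma \ref{sob}, the functions $G$, $v$, $I_1|Dv|$ are harmless, and so are their images under singular operators. By the same results, if $f$ is the image of $Dv$ or $G$ under a singular operator, then $\ip{f,\psi}=\ip{G_f,D\psi}$ with $G_f$ harmless.

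Put $w_j=\tilde\chi_jU_j\chi_jv\in H_0^1(\Omega;\mathbb C^2)$. Let $F$ be one of the fields making up $Dv$. The corresponding part of $Dw_j$ is $\tilde\chi_jU_j\chi_jF$ plus a harmless term.

For $\psi\in C_c^\infty(\Omega;\mathbb C^2)$, test \eqref{res} with $Q\chi_jV_j\tilde\chi_j\psi$. Commuting $D$ through this operator produces terms $\ip{f,\psi}$ of the kind just described. In the main term, $D\psi$ is paired with
\[
\tilde\chi_jV_j^*\chi_jQ^*F=\tilde\chi_jU_j\chi_jF+\tilde\chi_j(V_j^*-U_j)\chi_jF+\tilde\chi_jV_j^*\chi_j\nabla\mathcal B^*F.
\]
Replace $U_j,V_j$ by $U_j^0,V_j^0$ in the last two terms. They become harmless, by \eqref{ukid} and $(V_j^0)^*\nabla=0$. Therefore $\mathfrak a(w_j,\psi)=\ip{G_j,D\psi}$, with
\[
\nm{G_j}_q\le C\iota\big(\nm{\chi_jDv}_q+\nm{\chi_j\nabla\mathcal B^*Dv}_q\big)+C_\iota\mathcal L.
\]
By Lemmas \ref{scalar} and \ref{sob}, the same bound holds for $\nm{Dw_j}_q$.

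By \eqref{ukid}, $\chi_jF$ equals $V_j^0U_j^0\chi_jF$ up to a harmless term. Also $(1-\tilde\chi_j)U_j\chi_jF$ is harmless. So the same bound holds for $\nm{\chi_jDv}_q$. Sum the $q$-th powers over $j$, using the bounded overlap. This gives $\nm{Dv}_q\le C\iota\nm{Dv}_q+C_\iota\mathcal L$, and we take $\iota$ small.
\end{proof}

\section{The nonlinear system}\label{secnl}

Let $(\eta,u,p)$ be a smooth solution of \eqref{lag}. We choose the parameters in the following order:
\[
\sigma\ll\alpha,\qquad k\ge40/\sigma,\qquad K\gg1,\qquad T_1\gg K^3.
\]
Implicit constants may depend on $\sigma$ and $k$, and on $K$ unless stated otherwise. They do not depend on $T_1$. We write $A\ls_*B$ for $A\ls h^{-C\sigma}B$, where $C$ in the exponent is an absolute constant.

\subsection{Length scales}

Fix a time $T\ge1$ and put $h=T^{-1/2}$. Near $\p\Omega$ we use normal coordinates $(\tau_1,\tau_2,d)$. In the interior we use Cartesian coordinates with the same names. Define
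\[
\dd_+=\dd+h^{1+\sigma},\qquad \ell_t=h^\sigma T,\qquad \ell_\tau=h^{1+2\sigma},\qquad \ell=\ell_\tau\dd_+,\qquad \ell_0=h^{2+3\sigma}.
\]
A \emph{box} is a coordinate box in space-time whose sides in $t,\tau_1,\tau_2,d$ are comparable to $\ell_t,\ell_\tau,\ell_\tau,\ell$.

Let $Z$ be a smooth field tangent to $\p\Omega$. The flow of $hZ$ for unit time preserves $\p\Omega$, and its differential is $I+O(h)$. It is therefore uniformly bi-Lipschitz in stretched coordinates. Hence $\dd_+$ is comparable at all points of a box, and we can cover space-time by boxes with bounded overlap.

Put
\[
|f|_j=\sum_{i_0+\dots+i_3\le j}\ell_t^{i_0}\ell_\tau^{i_1+i_2}\ell^{i_3}\big|\p_t^{i_0}\p_{\tau_1}^{i_1}\p_{\tau_2}^{i_2}\p_d^{i_3}f\big|,\qquad M_j=|D\eta|_j+\dd_+^{-1}|\eta|_j.
\]
Different charts give comparable quantities, and we combine them with a fixed partition of unity. From the definitions,
\begin{equation}\label{rules}
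\begin{gathered}
|\nabla f|_j\ls\ell^{-1}|f|_{j+1},\qquad |\nabla\eta|_j\ls h^{-1}M_j,\qquad |\p_\tau\eta|_j\ls\ell_\tau^{-1}\dd_+M_{j+1},\\
|\nabla u|_j\ls h^{1-\sigma}M_{j+1},\qquad |u|_j\ls h^{2-\sigma}\dd_+M_{j+1}.
\end{gathered}
\end{equation}

The high tier is
\[
\E(T)=\nm{M_k+|\nabla u|_k}_{L^2([T/K^2,T]\times\Omega)}.
\]
Let $\E^+$ be the same norm taken over $I=[T/K^3,T]$. Throughout this section we assume that, for some $\varepsilon_1\le1$,
\begin{equation}\label{boot}
\mor{D_h\eta(T)}_h\le\varepsilon_1h^{2-\alpha},\qquad \E(T)\le\varepsilon_1T\qquad\text{for }1\le T\le T_2.
\end{equation}
We consider $T\in[T_1,T_2]$. Then $\E^+\ls\E(T)+\E(T/K)\ls\varepsilon_1T$.

Let $m(t,x)$ be the supremum of $M_4$ over a sufficiently enlarged box around $(t,x)$, taken inside $I\times\Omega$. Then $M_4$ at any point of a box is at most $m$ at any other point of that box.

\begin{lem}\label{point}
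For $t\in I$ and $0<h'\le h$,
\[
\mor{m(t)}_h\ls\varepsilon_1h^{2-2\alpha},\qquad \nm{m(t)}_{L^\infty}\ls\varepsilon_1h^{1+\delta-2\alpha},\qquad \mor{M_4(t)}_{h'}\ls_*\varepsilon_1h^{2-2\alpha}.
\]
\end{lem}

\begin{proof}
On the unit cube of $\R^4$ we have $\nm f_{W^{4,\infty}}\ls\epsilon^{-6}\nm f_{L^2}+\epsilon^{k-6}\nm f_{H^k}$. Rescale this to a box, whose volume is at least $h^3$, and take $\epsilon=h^\sigma$. We get
\[
m\ls h^{-6\sigma}\Big(\fint_{\rm box}M_0^2\Big)^{1/2}+\varepsilon_1h^{20}.
\]
By \eqref{boot} and Lemma \ref{hardy}, $\mor{M_0}_h\ls\varepsilon_1h^{2-\alpha}$ on $I$. This proves the first bound. The spatial part of a box has volume at least $h^{4+7\sigma}$ and lies in a tube of radius $h$. So the second bound follows from \eqref{tube}.

The tangent plane at any point contains a horizontal direction. Hence, for $r\le h$, a tube $\C_r$ occupies a fraction $O(r/\ell_\tau)$ of any box. It follows that
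\[
\int_{\C_r}M_4^q\ls_*\frac rh\int_{\C_{Ch}}m^q.
\]
By \eqref{tube} and H\"older's inequality, a radius $r\in[h',h]$ contributes $\ls_*(r/h)^{1-\beta-1/q}\mor m_h$ to $[M_4]_{2,h'}$. It contributes $\ls_*(h'/h)^{(1-\beta)(q-2)}(h/r)^{2\delta}\mor m_h^q$ to $[M_4]_{q,h'}^q$. Both prefactors are at most one, since $\delta\le1/10$ and $q\ge3$. Radii $r\ge h$ are covered by the first bound.
\end{proof}

Call a function \emph{small} if its norm in $L^2(I\times\Omega)$ is $\ls h^\sigma\E^+$. We write $\sm$ for any small function. Moser's product inequality on each box, together with Lemma \ref{point}, shows that
\begin{equation}\label{moser}
h^{-1-C\sigma}M_i\,(M_j+|\nabla u|_j)\ \text{ is small if }\ i,j\le k\ \text{ and }\ i+j\le k+3.
\end{equation}
The matrices $\F,\A,\G$ are polynomials in $\nabla\eta$. Products with further factors $h^{-1}M_l$, and the same total order, satisfy the same estimate. We therefore display only quadratic terms. We also note that $\nm{|u|_k}\ls\nm{|\nabla u|_k}$, by Poincar\'e's inequality.

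Say that $b$ is a \emph{multiplier of size $A$} if $|b|+\dd_+|Db|\ls A$. By Lemma \ref{hardy}, such a $b$ satisfies $\nm{D(b\varphi)}\ls A\nm{D\varphi}$ for $\varphi\in H_0^1$. By \eqref{rules} and Lemma \ref{point}, $\F$ and $\A$ have size $1$. The matrices $T\F_t$ and $T\A_t$ have size $h^{\delta/2}$.

\subsection{Energy evolution}

Let $\tilde\dd$ be a Whitney regularization of $\dd$ in stretched coordinates, cut off near the wall. Thus $\tilde\dd=0$ for $\dd\le h^{1+\sigma}$, $\tilde\dd\approx\dd$ for $\dd\ge Ch^{1+\sigma}$, and $|\nabla_{y,z}^j\tilde\dd|\ls\dd_+^{1-j}$. Let $\Z$ be one of the vector fields
\[
\ell_\tau\chi\p_{\tau_i}\quad(\chi\text{ a chart cutoff}),\qquad \ell_\tau\tilde\dd\,\p_i\quad(i=1,2,3),\qquad \ell_t\p_t.
\]
All of them are tangent to the boundary, and $|\Z^jf|\ls|f|_j$. We have $[D,\Z]=bD$ and $[\nabla,\Z]=b'\nabla$. The coefficients $b,b'$, their $\Z$-derivatives, and the matrices $\nabla\Z^jx$ with $j\ge1$ are multipliers of size $h^{2\sigma}$.

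\subsubsection{The differentiated system}

\begin{lem}\label{lin}
Let $W=\Z^k\eta$ or $W=\Z^{k-1}\eta$. There is a correction $c$, with $Dc$, $TDc_t$ and $c_{tt}$ small, such that $\tilde W=W+c$ vanishes on $\p\Omega$ and $\dv_\A\tilde W=0$. Moreover, for all $\psi\in\F\mathcal H$,
\begin{equation}\label{lineq}
\big|\ip{\rho_0\tilde W_{tt},\psi}+\ip{\G\nabla\tilde W_t,\nabla\psi}+\ip{\p_3\tilde W,\p_3\psi}\big|\le e(t)\nm{D\psi},\qquad \nm e_{L^2(I)}\ls h^\sigma\E^+.
\end{equation}
\end{lem}

\begin{proof}
We treat the order $k$; the order $k-1$ is the same.

{\bf The constraint.} Apply the Lie derivative along $\Z$ $k$ times to the identity
\[
dX_1\wedge dX_2\wedge dX_3=dx_1\wedge dx_2\wedge dx_3,
\]
and expand $X=x+\eta$. Every remaining term contains $\eta$. Write each term as an exact form, leaving undifferentiated the $\eta$-factor of highest order. The terms of order $k$ in $\eta$ add up to $\dv(\A^TW)$. So $\dv(\A^TW+c_0)=0$, where $c_0\in H_0^1$ is a sum of terms
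\[
(\Z^i\eta_{i'})\,\nabla\Z^j\xi\times\nabla\Z^l\xi',\qquad i<k,\quad i+j+l=k.
\]
Here $\xi,\xi'$ are components of $x$ or $\eta$, and a differentiated $\eta$-factor has order at most $k/2$.

Since $j+l\ge1$, each term contains either a multiplier of size $h^{2\sigma}$ or a second factor of $\eta$. When $D$ falls on a differentiated factor, the loss $\dd_+^{-1}$ is paid by $|\Z^i\eta|\ls\dd_+M_i$. Thus
\[
|Dc_0|+\ell_t|D\p_tc_0|\ls h^{2\sigma}M_k+h^{-1-C\sigma}\sum M_iM_j,
\]
with indices as in \eqref{moser}. In $\p_t^2c_0$, the only factor of order above $k$ is $\Z^{k-1}u_t=O(\ell_t^{-1}|u|_k)$. Put $c=\F(I-Q)c_0$. Then $c$ has the stated bounds, and $\A^T\tilde W=Q(\A^TW)\in\mathcal H$.

{\bf The momentum equation.} Put
\[
Y=\nabla_\A p=D\cdot\Theta-\rho_0u_t,\qquad \Theta=(h^{-1}\G\nabla u,\ \p_3\eta).
\]
Up to the products in \eqref{moser}, $|\Theta|_j\ls h^{-\sigma}M_{j+1}$ for $j<k$. We have $Y\cdot dX=dp$. Applying the Lie derivative $k$ times and testing with $\varphi\in\mathcal H$ gives
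\begin{equation}\label{lie}
\ip{\Z^kY,\F\varphi}=-\sum_{j=1}^k\binom kj\ip{\Z^{k-j}Y,\ \varphi\cdot\nabla\Z^j(x+\eta)}.
\end{equation}

We have $\Z^j(D\cdot\Theta)=D\cdot\Z^j\Theta+\sum_{i<j}b_iD\Z^i\Theta$, with multipliers $b_i$ of size $h^{2\sigma}$. Also $\Z^k\Theta=(h^{-1}\G\nabla W_t,\p_3W)+\sm$ and $\Z^k(\rho_0u_t)=\rho_0W_{tt}+\sm$. Hence the left side of \eqref{lie} gives the three terms of \eqref{lineq} for $W$, with $\psi=\F\varphi$ and an admissible error.

On the right side, the terms containing $\nabla\Z^jx$ or $\nabla\Z\eta$ are admissible, because these are multipliers of size $h^{2\sigma}$. For the terms containing $W'=\Z^j\eta$ with $j\ge2$, use \eqref{rules} to write
\[
\Z^{k-j}Y=\p_3\Theta'+\dd_+^{-1}\Theta'',\qquad \Theta'=\Z^{k-j}\p_3\eta,\qquad |\Theta''|\ls_*M_{k-j+2},
\]
again up to products. The term with $\Theta''$ is admissible by Hardy's inequality and \eqref{moser}. Since $\dv\varphi=0$, two integrations by parts give
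\[
\ip{\p_3\Theta',\varphi\cdot\nabla W'}=-\ip{\Theta',\p_3\varphi\cdot\nabla W'}+\ip{\varphi\cdot\nabla\Theta',\p_3W'}.
\]
This is $\ls_*h^{-1}\nm{M_{k-j+1}M_j}\,(\nm{\p_3\varphi}+\nm{\varphi/\dd_+})$, which is admissible too. Finally, the bounds on $c$ allow us to replace $W$ by $\tilde W$.
\end{proof}

\subsubsection{Tangential, interior and temporal derivatives}

\begin{prop}\label{energy}
For $W=\Z^k\eta$,
\begin{equation}\label{en}
\int_{T/K^2}^T\big(\nm{DW}^2+\nm{\nabla W_t}^2\big)\le CK\E(T/K)^2+C_Kh^\sigma(\E^+)^2,
\end{equation}
where $C$ is independent of $K$.
\end{prop}

\begin{proof}
Put $W^\sharp=\F\A_t^T\tilde W$. Both $\tilde W$ and $\tilde W_t+W^\sharp=\F\p_t(\A^T\tilde W)$ belong to $\F\mathcal H$, and $\|DW^\sharp\|\ls h^{\delta/2}T^{-1}\|D\tilde W\|$.

Test \eqref{lineq} with $\tilde W+\Lambda(\tilde W_t+W^\sharp)$, where $\Lambda=\Lambda(\Omega,\rho_0)$ is large. Integrate the inertial terms by parts in time. The functional
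\[
\mathfrak E=\tfrac12\ip{\G\nabla\tilde W,\nabla\tilde W}+\ip{\rho_0\tilde W_t,\tilde W+\Lambda W^\sharp}+\tfrac\Lambda2\big(\|\sqrt{\rho_0}\,\tilde W_t\|^2+\|\p_3\tilde W\|^2\big)
\]
is equivalent to $\|\nabla\tilde W\|^2+\|\tilde W_t\|^2$, and it satisfies
\[
\mathfrak E'+c\big(\|\p_3\tilde W\|^2+\|\nabla\tilde W_t\|^2\big)\ls e^2+he\,\mathfrak E^{1/2}+h^\sigma T^{-1}\mathfrak E.
\]
Since $h^2T=1$, the left side of \eqref{en} is at most $C\mathfrak E(t_0)+C_Kh^\sigma(\E^+)^2$ for every $t_0\in I'=[T/K^3,T/K^2]$.

We now average over $t_0\in I'$. The contributions of $W_t$ and $c$ to this average are at most $C_Kh^\sigma(\E^+)^2$. It remains to consider $\nm{\nabla W}^2$.

Suppose that $\Z$ is spatial. The lengths $\ell_\tau$ and $\ell$ decrease as $T$ increases. So $|\nabla W|\le C(T/K)^{1/2}M_k$, where $M_k$ is formed with the lengths belonging to $T/K$. The average of $\nm{\nabla W}^2$ over $I'$ is therefore at most $CK\E(T/K)^2$.

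Suppose that $\Z=\ell_t\p_t$, and put $W'=\Z^{k-1}\eta$, so that $W=\ell_tW'_t$. Test \eqref{lineq} for $W'$ with $\F\p_t(\A^T\tilde W')$, this time without integrating by parts. In $L^2(I\times\Omega)$ we have $\|D\tilde W'\|+\|\tilde W'_{tt}\|\ls\E^+$ and $\|D\tilde W'_t\|\ls\E^+/\ell_t$. So
\[
\int_I\|\nabla\tilde W'_t\|^2\ls(\E^+)^2/\ell_t,\qquad\text{and hence}\qquad \int_I\nm{\nabla W}^2\ls h^\sigma T(\E^+)^2.
\]
This finishes the proof.
\end{proof}

\subsection{ODE regularity}

In the region $\dd\ls h^{1+\sigma}$ we have $\ell\approx\ell_0$, and the fields $\Z$ contain no normal derivative. We recover it from an ordinary differential equation in time. Let $\N=\ell_0\p_d$.

\begin{prop}\label{normal}
In a fixed collar of $\p\Omega$, the integral $\int_{T/K^2}^T(\|\N^kD\eta\|^2+\|\N^k\nabla u\|^2)$ is bounded by the right side of \eqref{en}.
\end{prop}

\begin{proof}
Put $\nu=\p_3d$ and $w=\N^k\p_d\eta$. Then $\p_d\nu=0$, and $\p_3=\nu\p_d+Z$, where $Z$ is a combination of the fields $\p_{\tau_i}$. Exchanging a normal derivative for a tangential one gains a factor:
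\begin{equation}\label{gain}
|\ell_0\p_\tau f|_j\ls h^{1+\sigma}|f|_{j+1},\qquad |\N^j\p_\tau\eta|\ls h^\sigma M_j\quad(j\ge1).
\end{equation}
Consequently $|\N^kD\eta|\ls(h+|\nu|)|w|+\sm$ and $|\N^k\nabla u|\ls|w_t|+\sm$.

Let $\mathbf n=\A\nabla d$. This vector is a fixed smooth multiple of $\p_{\tau_1}X\times\p_{\tau_2}X$, so it involves only tangential derivatives of $\eta$. By \eqref{gain}, $\N^j\mathbf n=O(M_j)$ for $j\ge1$, up to products. The constraints give
\[
\mathbf n\cdot\p_d^2\eta=O(\A)(\p_\tau\nabla\eta,\nabla\eta),\qquad \mathbf n\cdot\p_du=O(\A)\p_\tau u.
\]
Apply $\ell_0\N^{k-1}$ to the first identity and $\N^k$ to the second. By \eqref{gain} and \eqref{moser},
\begin{equation}\label{nw}
\mathbf n\cdot w=\sm,\qquad \mathbf n\cdot w_t=\sm.
\end{equation}

Next, expand
\[
Y=|\mathbf n|^2\p_d^2u+\nu^2\p_d^2\eta+Z\p_3\eta+\nu\p_dZ\eta+Y',
\]
where $Y'$ consists of $-\rho_0u_t$ and terms of the types $\G\p_\tau\nabla u$, $\nabla\G\nabla u$ and $\G\nabla u$. Apply $\ell_0\N^{k-1}$. By \eqref{gain}, the third term gives $h\sm$ and the fourth gives $\nu\sm$. The term $Y'$ and the commutators with $|\mathbf n|^2$ give $h\sm$, by \eqref{gain} and \eqref{moser}. Hence
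\begin{equation}\label{Y1}
\ell_0\N^{k-1}Y=|\mathbf n|^2w_t+\nu^2w+(h+|\nu|)\sm.
\end{equation}

To eliminate the pressure, note first that $\nm{|\ell_0Y|_{k-1}}_{L^2(I\times\Omega)}\ls\E^+$. Since $Y\cdot dX$ is closed, $\p_d(\p_\tau X\cdot Y)=\p_\tau(\p_dX\cdot Y)$. Therefore
\[
\ell_0\N^{k-1}(\p_\tau X\cdot Y)=\N^{k-2}\ell_0\p_\tau(\p_dX\cdot\ell_0Y)=h\sm.
\]
For $j\ge1$ we have $\N^j\p_\tau X=O(\ell_0+M_j)$, so by \eqref{moser} the commutators with $\p_\tau X$ are also $h\sm$. Thus the component of $\ell_0\N^{k-1}Y$ orthogonal to $\mathbf n$ is $h\sm$. With \eqref{Y1} we obtain
\begin{equation}\label{ode}
|\mathbf n|^2w_t+\nu^2w=f\,\mathbf n+(h+|\nu|)\sm,\qquad \nm f_{L^2(I\times\Omega)}\ls\E^+.
\end{equation}

Multiply \eqref{ode} by $w$, and use \eqref{nw} and $|\mathbf n_t|\ls h^\sigma/T$. For $t_0\in I'$ we get
\[
\sup_{[t_0,T]}\nm w^2+\int_{t_0}^T\nm{\nu w}^2\le C\nm{w(t_0)}^2+C_Kh^\sigma(\E^+)^2.
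\]
Multiplying \eqref{ode} by $w_t$ instead gives the same bound for $\int_{t_0}^T\nm{w_t}^2$. We conclude by averaging over $t_0$, as for a spatial field in Proposition \ref{energy}.
\end{proof}

\subsection{The nonlinear source}

Put $\zeta=Q\eta\in\mathcal H$ and $\eta^\sharp=\eta-\zeta=\mathcal B\dv\eta$. We write the equation for $\zeta$ as the slow linear problem with a source. It is important that the source at time $T$ can be estimated in the norms belonging to all later times.

\begin{prop}\label{source}
For $T\in[T_1,T_2]$ there is a field $G(T)$ such that, at time $T$,
\begin{equation}\label{slow}
\ip{\nabla\zeta_t,\nabla\varphi}+\ip{\p_3\zeta,\p_3\varphi}=\ip{G,\p_3\varphi}\quad\text{for all }\varphi\in\mathcal H.
\end{equation}
For all $h'\le h=T^{-1/2}$,
\[
\mor{G(T)}_{h'}+\mor{D_h\eta^\sharp(T)}_{h'}\ls\varepsilon_1h^{2+\delta/2}.
\]
\end{prop}

\begin{proof}
We have $\F^TY=\nabla p$ and $\nabla\eta^T\p_3^2\eta=\p_3(\nabla\eta^T\p_3\eta)-\nabla|\p_3\eta|^2/2$. So, modulo gradients,
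\begin{equation}\label{rhs}
-\Delta\zeta_t-\p_3^2\zeta=\p_3(\p_3\eta^\sharp+\nabla\eta^T\p_3\eta)+\Delta\eta_t^\sharp+\F^T\big((\Delta_\A-\Delta)u-\rho_0u_t\big)+\nabla\eta^T\Delta u.
\end{equation}
Call a function \emph{acceptable} if its $\mor\cdot_{h'}$ norm is $\ls\varepsilon_1h^{2+\delta/2}$ for all $h'\le h$. Singular operators and vertical integration within $\Omega$ preserve this property. By Lemma \ref{point}, every function that is $\ls_*h^{-1}M_4^2+hM_4$ is acceptable. This covers $\nabla\eta^T\p_3\eta$ and $u_t$.

The constraint $\det\F=1$ reads $\dv(\eta+\Psi)=0$, where $\Psi$ is a sum of terms $\eta\nabla\eta$ and $\eta\nabla\eta\nabla\eta$. By \eqref{rules}, $|\Psi|+|D\Psi|\ls_*h^{-1}M_1^2$. Since $\eta^\sharp=-(I-Q)\Psi$, the field $D\eta^\sharp$ is acceptable.

{\bf The viscous terms.} The coefficient of $\p_df$ in $(\A-I)\nabla f$ is $\mathbf n-\nabla d=O(\p_\tau\eta)$. By \eqref{rules},
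\[
|(\A-I)\nabla f|_j\ls_*h^{-2}M_2|f|_{j+1},\qquad j=0,1.
\]
Take $f=u$ and $f=\nabla u$. We find that $(\Delta_\A-\Delta)u$, $\dv u=-(\A-I):\nabla u$ and $\nabla\dv u$ are all $\ls_*h^{-1}M_4^2$.

On $\p\Omega$ we have $\p_\tau u=\p_\tau\eta=0$, so $\dv u\in H_0^1$. Therefore $\Delta\eta^\sharp_t=\Delta\mathcal B\dv u$ is obtained from $\dv u$ and $\nabla\dv u$ by singular operators. It is acceptable.

{\bf The normal force.} The last term of \eqref{rhs} equals
\[
\sum_i(\p_{\tau_i}\eta\cdot\Delta u)\nabla\tau_i+(\p_d\eta\cdot\Delta u)\nabla d.
\]
The first sum is $\ls_*h^{-1}M_4^2$. So is the second term outside a fixed collar. We are left with $f\nabla d$, where $f$ is supported in the collar and $|f|_1\ls_*h^{-1}M_4^2/\dd_+$.

This force is nearly a gradient. Choose $\chi\in C_c^\infty([0,1))$ with $\chi(0)=1$, and put
\[
\Gamma(\tau,d)=-\int_0^\infty\chi(s/h)f(\tau,d+s)\,ds.
\]
Then
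\[
|f\nabla d-\nabla\Gamma|(x)\ls_*h^{-1}\int_0^h|f|_1(\tau,d+s)\,ds\ls_*h^{-4}\int_{|x'-x|<Ch}\frac{m^2}{\dd_+}\,dx'.
\]
In the last step we averaged over the tangential sides of the boxes. The vertical integral of this remainder is $\ls_*H(x_*)$, where
\[
H(x_*)=h^{-3}\int_{\C_{Ch}(x_*)}\frac{m^2}{\dd_+}\ls_*h^{-5/2}\nm m_{L^q(\C_{Ch}(x_*))}^2.
\]
Here we used H\"older's inequality and \eqref{mink}.

Put $\mathfrak h=h^{\delta-2}\mor m_h^2$. By \eqref{tube} and Fubini's theorem,
\[
\nm H_{L^\infty}\ls_*h^{\beta-1}\mathfrak h,\qquad \int_{\C_r\cap\Omega}H^2\ls_*r^{2\beta}\mathfrak h^2\quad(r\ge h).
\]
The first bound extends the second to all $r>0$. Together they give $\mor{H1_\Omega}_{h'}\ls_*\mathfrak h$ for $h'\le h$. By Lemma \ref{point}, $\mathfrak h\ls\varepsilon_1^2h^{2+\delta-4\alpha}$, so $H1_\Omega$ is acceptable.

We obtain $G$ by integrating vertically those terms of \eqref{rhs} that are not already of the form $\p_3(\cdot)$.
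\end{proof}

\subsection{Global energy estimates}

We first improve the bound on the high tier.

\begin{prop}\label{high}
If $K$ and $T_1$ are large and $\varepsilon_1/\varepsilon$ is large, then $\E(T)\le\varepsilon_1T/2$ for $T\in[T_1,T_2]$.
\end{prop}

\begin{proof}
The basic energy identity is
\[
\tfrac12\tfrac d{dt}\big(\nm{\sqrt{\rho_0}\,u}^2+\nm{\p_3\eta}^2\big)+\nm{\nabla_\A u}^2=0.
\]
The gradient $\nabla\eta$ is small on $[0,T_2]$, by the local theory and Lemma \ref{point}. So $\int_0^T\nm{\nabla u}^2\ls\varepsilon^2$, and $\nm{D_h\eta(t)}\ls\varepsilon$ for $t\le T$. The terms of order zero in $\E(T)$ are thus $\ls\varepsilon T^{1/2}$.

On a cube, the $H^k$ norm is controlled by the $L^2$ norm and the pure derivatives of order $k$. Apply this on boxes to $D\eta$, $\nabla u$ and $\eta$. Where $\dd\ge Ch^{1+\sigma}$, apply it also on Euclidean cubes of side $\ell$, to control $\ell^k\p_d^k$ by the derivatives $\ell^k\p_i^k$.

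The pure derivatives of $D\eta$ and $\nabla u$ are estimated in Propositions \ref{energy} and \ref{normal}, up to small commutators. Those of $\eta$, with the weight $\dd_+^{-1}$, follow from Hardy's inequality for $\Z^k\eta$ and from $\dd_+^{-1}|\N^k\eta|\ls h^{2\sigma}M_{k-1}$. Hence
\[
\E(T)^2\le CK\E(T/K)^2+C_Kh^\sigma(\E^+)^2+C\varepsilon^2T\le(C/K+C_Kh^\sigma)\varepsilon_1^2T^2+C\varepsilon^2T,
\]
with $C$ independent of $K$. Choose $K$ first and then $T_1$.
\end{proof}

We next improve the decay of the low tier.

\begin{prop}\label{low}
If $T_1$ is large and $\varepsilon_1/\varepsilon$ is large depending on $T_1$, then
\[
\mor{D_h\eta(T)}_h\le\tfrac12\varepsilon_1h^{2-\alpha}\qquad\text{for }T\in[2T_1,T_2].
\]
\end{prop}

\begin{proof}
Replace $G$ by zero after time $T$, and continue $\zeta$ for $t>T$ by solving \eqref{slow}. This is an ordinary differential equation in $\mathcal H$ with a bounded, nonpositive generator.

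Since $\dv\eta\in H_0^1$, the local theory gives $\nm{\Delta\zeta(T_1)}_{L^{10}}\le C(T_1)\varepsilon$. Vertical integration and H\"older's inequality yield $\ip{\nabla\zeta(T_1),\nabla\varphi}=\ip{G_0,\p_3\varphi}$, with $\mor{G_0}_h\le C(T_1)\varepsilon\le\varepsilon_1$.

Take the Laplace transform in $t-T_1$ along the line $\operatorname{Re}\lambda=1/T$. Then $\hat\zeta(\lambda)$ solves \eqref{res} with right side $\ip{G_0+\hat G(\lambda),\p_3\varphi}$. By Proposition \ref{source},
\[
\mor{G_0+\hat G(\lambda)}_h\ls\varepsilon_1+\varepsilon_1\int_{T_1}^Tt^{-1-\delta/4}\,dt\ls\varepsilon_1.
\]
The energy estimate gives $\|D_h\hat\zeta\|\ls\varepsilon_1$ on the whole line. For $|\lambda|\le h^{2-3\sigma}$, the scales $|\lambda|^{1/2}$ and $h$ differ by a factor at most $h^{-3\sigma/2}$. So Proposition \ref{resolvent} gives $\mor{D_h\hat\zeta}_h\ls_*\varepsilon_1$ in that range.

Let $\varpi=h^\sigma\ell_t$. Choose $\chi\in C_c^\infty(0,1)$ with integral one and vanishing moments of orders $1,\dots,k$. Let $\hat\chi$ be its Laplace transform, and put
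\[
\bar\zeta=\int\chi(s)\zeta(T-\varpi s)\,ds=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=1/T}e^{\lambda(T-T_1)}\hat\chi(\varpi\lambda)\hat\zeta(\lambda)\,d\lambda.
\]
Taylor's formula and the bound on $\E(T)$ give
\[
\|D(\bar\zeta-\zeta(T))\|\ls h^{\sigma(k-1)}\varepsilon_1T\le\varepsilon_1h^{20}.
\]
The function $\hat\chi$ decays rapidly on the line. Hence the range $|\lambda|>h^{2-3\sigma}$ contributes $O(\varepsilon_1h^{20})$ to $\|D\bar\zeta\|$. The remaining range contributes $\ls_*\varepsilon_1/\varpi\ls_*\varepsilon_1h^2$ to $\mor{D\bar\zeta}_h$.

Adding $D\eta^\sharp$, we get
\[
D\eta(T)=F_1+F_2,\qquad \mor{F_1}_h\ls_*\varepsilon_1h^2,\qquad \nm{F_2}\ls\varepsilon_1h^{20}.
\]
Where $|F_2|\le|F_1|$, we have $|D\eta|\le2|F_1|$. On the rest of $\Omega$ we have $|D\eta|\ls\min(\varepsilon_1,|F_2|)$, and this function has $L^q$ norm $\ls\varepsilon_1h^{10}$. Therefore $\mor{D\eta(T)}_h\ls\varepsilon_1h^{2-C\sigma}$. Since $C\sigma<\alpha/2$, it suffices to take $T_1$ large.
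\end{proof}

\begin{thm}\label{ap}
There are $C_*$, $m_0$ and $\varepsilon_0>0$ such that, if $\varepsilon\le\varepsilon_0$, then \eqref{boot} holds with $\varepsilon_1=C_*\varepsilon$ as long as the solution exists.
\end{thm}

\begin{proof}
Fix $\sigma,k,K,T_1$ as above. Then fix $m_0$ and a large $C_*$, and finally a small $\varepsilon_0$. By the local theory, \eqref{boot} holds with a factor $1/2$ for $T\le2T_1$. Both quantities in \eqref{boot} are continuous in $T$. For $T\ge2T_1$, Propositions \ref{high} and \ref{low} improve both bounds by a factor $1/2$. The theorem follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
All the lengths in the definition of $\E(T)$ are at least $h^3$. So Theorem \ref{ap} bounds $\nm\eta_{H^5}+\nm u_{H^5}$ on finite time intervals, and the solution is global. By Lemma \ref{point}, at time $T$,
\[
\nm{M_1}_{L^\infty}\ls\varepsilon h^{1+\delta-2\alpha},\qquad \nm{M_1}\ls\varepsilon h^{2-2\alpha}.
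\]
Together with \eqref{rules}, these bounds give \eqref{dec1} and \eqref{dec2}.
\end{proof}

\appendix

\section{Analytic tools}\label{app}

\begin{lem}\label{hardy}
Let $w\in H_0^1(\Omega)$. On a stretched ball of radius $s\ls1$ centred on $\p\Omega$, we have $\fint|w|^p\ls s^p\fint|Dw|^p$ for $1\le p\le2$. Moreover,
\[
\int\omega_{a,r}^2|w/\dd|^p\ls\int\omega_{a,r}^2|Dw|^p\qquad\text{for }2\le p\le4,\ r\ge h.
\]
\end{lem}

\begin{proof}
Let $x^0\in\p\Omega$, with unit normal $n$. If $|n_*|\ge1/2$, take the horizontal section through $x^0$ of an exterior ball. If $|n_*|<1/2$, take a horizontal section at vertical distance $cs$ from $x^0$. In either case, the stretched ball of radius $s$ contains a horizontal disc of radius $c's$ that lies outside $\Omega$. The trace and Poincar\'e inequalities give the first claim.

The case $p=1$ and the usual telescoping of averages bound $|w|/\dd$ by the maximal function of $Dw$ over stretched balls of bounded radius. The weight is comparable on such balls, so the second claim follows.
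\end{proof}

\begin{lem}\label{sob}
We have $[f^\flat]_{q,h}\ls[f]_{2,h}$ and $[f]_{q,h}\ls[f]_{2,h}+[Df]_{2,h}$. For each $f$ there is $G_f$ such that $[G_f]_{q,h}\ls[f]_{2,h}$ and $\ip{f,\psi}=\ip{G_f,D\psi}$ for all $\psi\in H_0^1(\Omega)$.
\end{lem}

\begin{proof}
By \eqref{tube}, $f^\flat\ls h^{\beta-1}[f]_{2,h}$. Also $\int\omega^2(f^\flat)^2\ls\int\omega^2|f|^2$. This proves the first bound. The second follows from it by Sobolev's inequality on stretched unit balls.

For the last claim, put $w=(1+D^*D)^{-1}(1_\Omega f)$. The kernel of this operator decays exponentially in stretched coordinates, so $w$, $Dw$ and $D^2w$ have $[\cdot]_{2,h}$ norms $\ls[f]_{2,h}$. Now $\ip{f,\psi}=\ip{Dw,D\psi}+\ip{w,\psi}$, and in the last term we integrate $w$ vertically.
\end{proof}

We use the following form of the real-variable theorem of Caffarelli--Peral \cite{CP} and Shen \cite[Theorem 4.2.3]{S}.

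\begin{lem}\label{shen}
Let $2<q<q_1$, let $B_0$ be a ball, and let $F\in L^2(4B_0)$ and $G\in L^q(4B_0)$. Suppose that for each ball $B\subset2B_0$ with $|B|\le c|B_0|$ we have $|F|\le|F_B|+|R_B|$ on $2B$, where
\[
\fint_{2B}|F_B|^2\ls\fint_{4B}|G|^2,\qquad \Big(\fint_{2B}|R_B|^{q_1}\Big)^{2/q_1}\ls\fint_{4B}(|F|^2+|G|^2).
\]
Then $(\fint_{B_0}|F|^q)^{1/q}\ls(\fint_{4B_0}|F|^2)^{1/2}+(\fint_{4B_0}|G|^q)^{1/q}$.
\end{lem}

The weights $\omega_{a,r}^2$ are translates and dilates of a single $A_1$ weight. By \cite{Wa,D}, a principal value convolution with kernel $\Phi(x/|x|)|x|^{-3}$, where $\Phi\in L^2(S^2)$ has mean zero, is bounded on $L^p(\omega^2)$ for $2\le p<\infty$. Its norm is $\ls\nm\Phi_{L^2(S^2)}$.

By a \emph{singular operator} we mean a finite sum of compositions of operators of three kinds: these convolutions, multiplications by bounded smooth functions, and pseudodifferential operators of order zero with compactly supported kernels. Singular operators and their adjoints are bounded on $L^p(\omega^2)$ for $p\ge2$, uniformly in $a$ and $r$. They are therefore bounded on $L^2(\omega^{-2})$ and in the norms \eqref{norms}. We write $\mathbb P$ for the Leray projection in $\R^3$, and $I_1$ for convolution with $|x|^{-2}$.

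By \cite{CM} and the usual decomposition of $\Omega$ into star-shaped pieces, there is a Bogovski\u\i\ operator $\mathcal B$ with the following properties. It is pseudodifferential of order $-1$, and its kernel has compact support. If $f$ is supported in $\overline\Omega$ and has mean zero, then $\mathcal Bf$ is supported in $\overline\Omega$ and $\dv\mathcal Bf=f$. Consequently
\[
Q=I-\mathcal B\dv
\]
projects $H_0^1(\Omega)$ onto $\mathcal H$. Both $Q$ and $[\p_i,Q]$ are singular operators.

Finally we localize Ukai's transformation \cite{U}. Fix a unit vector $n$. Write $x=(x',x_n)$, and let $\xi=(\xi',\xi_n)$ be the dual variable. Put $s=i\xi_n+|\xi'|$, and define the Fourier multipliers
\[
U^0v=v'+\frac{\xi'(\xi'\cdot v')}{|\xi'|s}+\frac{i\xi'}{s}v_n,\qquad
V^0w=\Big(w-\frac{\xi'(\xi'\cdot w)}{|\xi'|s},\ -\frac{i\xi'\cdot w}{s}\Big).
\]
If $\xi\cdot v=0$, then $U^0v=v'+i\xi'v_n/|\xi'|$. So $U^0$ maps $\xi^\perp$ isometrically onto $\mathbb C^2$, and its inverse is $V^0$. Hence
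\begin{equation}\label{ukid}
\dv V^0=0,\qquad V^0U^0\mathbb P=\mathbb P,\qquad (V^0)^*\mathbb P=U^0\mathbb P.
\end{equation}

\begin{lem}\label{ukai}
The operators $U^0,V^0$ are singular operators. For each $\iota>0$ there are finitely many balls $B_j$ covering $\overline\Omega$, with overlap bounded independently of $\iota$, together with the following objects.
\begin{enumerate}
\item Cutoffs $\chi_j,\tilde\chi_j\in C_c^\infty(B_j)$, with $\sum\chi_j^2=1$ near $\overline\Omega$ and $\tilde\chi_j=1$ near $\operatorname{supp}\chi_j$.
\item Unit vectors $n_j$ and convex cones $\Gamma_j$ around them, with $((\overline\Omega\cap B_j)+\Gamma_j)\cap B_j\subset\overline\Omega$.
\item Homogeneous convolution operators $U_j,V_j$ of order zero, whose kernels are smooth away from the origin and supported in $\Gamma_j$. Let $U_j^0,V_j^0$ be the multipliers above for $n=n_j$. Then $U_j-U_j^0$, $V_j-V_j^0$ and their adjoints have norm at most $\iota$ on $L^p(\omega^2)$, for $p=2,q$.
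\end{enumerate}
\end{lem}

\begin{proof}
The symbols $1/(|\xi'|s)$ and $1/s$ have kernels $1_{x_n>0}/(2\pi|x|)$ and $1_{x_n>0}\,x_n/(2\pi|x|^3)$. Apart from the identity, $U^0$ and $V^0$ consist of two tangential derivatives of the first kernel and one tangential derivative of the second. These are multiples of the Dirac mass plus principal value kernels with bounded angular part.

Multiply both kernels by $\chi(x_n/(\epsilon|x|))$, where $\chi$ is smooth, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. This defines $U$ and $V$, with kernels supported in $\Gamma=\{x_n\ge\epsilon|x|\}$. Tangential derivatives of the cutoff are $O(|x|^{-1})$ and $O(|x|^{-2})$, uniformly in $\epsilon$. So the angular parts change by bounded functions supported in a set of measure $O(\epsilon)$, and the Dirac coefficients change by $O(\epsilon)$. The operator errors are therefore $O(\epsilon^{1/2})$.

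Fix $\epsilon$ so that these errors are below $\iota$. Cover $\overline\Omega$ by balls of one small radius, so that in each ball the boundary is either absent or a graph with slope less than $\epsilon$. Take for $n_j$ an inward normal at a boundary point of $B_j$, or any unit vector if there is no such point.
\end{proof}

\end{document}
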